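\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,indentfirst}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{oss}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\res}{\mathbin{\llcorner}}

\begin{document}

\title{\textbf{The regularity of Elliptic Legendrian Integral Cycles}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract}. Special Legendrian cycles in $S^5$ are the Legendrian cycles of constant phase. We show that singularities remain isolated when the phase varies with the point in a Lipschitz way and with the tangent plane at any rate $k<1$, and that their number is at most quadratic in the mass. The threshold $1$, the Lipschitz condition and the quadratic order are optimal. The result holds for all uniformly elliptic $2$-cycles tangent to a distribution of rank four, in particular for Gromov's elliptic structures. No calibration or minimality is assumed.

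\section{Introduction}

The tangent cones to a Special Lagrangian current in a Calabi-Yau $3$-fold are cones over \textit{Special Legendrian cycles} of $S^5$, see \cite{HL}. Bellettini and Rivi\`ere proved in \cite{BR} that such a cycle has finitely many singular points. Like the proofs of Taubes \cite{T} and Rivi\`ere and Tian \cite{RT} for pseudoholomorphic cycles in dimension four, theirs rests on two facts: the tangent planes intersect each other positively, and the current is semi-calibrated. De Lellis, Spadaro and Spolaor \cite{DSS} later showed that the second fact suffices. We show that a quantitative form of the first also suffices. This takes the theorem out of calibrated geometry, to fully nonlinear equations and inequalities.

\medskip

\textbf{Setting and results}. An \textit{integral cycle} in an open set $U\subset\R^n$ is here an integer multiplicity rectifiable $2$-current $C$ with locally finite mass and no boundary in $U$. We write $S$ for its support, $\mu$ for its mass measure, $M(C)$ for its mass, $\theta\geq1$ for its multiplicity and $\xi$ for its orienting unit simple $2$-vector. Multivectors carry the euclidean norm. A point of $S$ is \textit{regular} if, near it, $C$ is a constant multiple of an embedded $C^1$ surface. The other points form the closed set $\Sing C$.

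A cycle in $S^5\subset\C^3$ is \textit{Legendrian} if the $3$-plane $x\wedge\xi(x)$ is Lagrangian for $\mu$-a.e.\ $x$. Its \textit{phase} is the unit complex number
\[e^{i\vartheta(x)}=\langle dz^1\wedge dz^2\wedge dz^3,\;x\wedge\xi(x)\rangle .\]
Special Legendrian cycles are those of phase $1$.

\begin{thm}\label{thm:sphere}
Let $0\leq k<1$ and $L\geq0$. Let $C$ be a Legendrian integral cycle in $S^5$ such that, for all $x,y$ in a set of full $\mu$-measure,
\begin{equation}\label{eq:phase}
|e^{i\vartheta(x)}-e^{i\vartheta(y)}|\leq k\,|\xi(x)-\xi(y)|+L\,|x-y| .
\end{equation}
Then $C$ has at most $K(1+L)^4M(C)^2$ singular points, and its regular part is of class $C^{1,\beta}$. The positive constants $K$ and $\beta$ depend only on $k$.
\end{thm}

\begin{oss}
The cycles of \cite{BR} have $k=L=0$. For $k=1$ the singular set can be a circle. The same happens for $k=0$ if $|x-y|$ is replaced by $|x-y|^\gamma$ with any $\gamma<1$. The order $M(C)^2$ is attained by Special Legendrians. These examples are in section \ref{sec:ex}.
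\end{oss}

Neither the sphere nor the contact condition is needed. If $H$ is an oriented $4$-plane, every $\xi\in\Lambda^2H$ splits as $\xi^++\xi^-$, with $\xi^\pm$ in the space $\Lambda^\pm H$ of self-dual, respectively anti-self-dual, $2$-vectors. Let $0\le k<1$ and $L>0$. We say that an integral cycle in $U\subset\R^n$ is \textit{$(k,L)$-elliptic} if there are an $L$-Lipschitz field $x\mapsto H_x$ of oriented $4$-planes on $S$ and a set $S_0\subset S$ of full measure such that $\xi(x)\in\Lambda^2H_x$ on $S_0$ and
\begin{equation}\label{eq:ell}
|\xi^+(x)-\xi^+(y)|\leq k\,|\xi^-(x)-\xi^-(y)|+L\,|x-y|\qquad\text{for }x,y\in S_0 .
\end{equation}
Two oriented $2$-planes $P,P'$ of $H$ satisfy
\begin{equation}\label{eq:wedge}
\langle P\wedge P',H\rangle=\tfrac12\left(|P^--P'^-|^2-|P^+-P'^+|^2\right).
\end{equation}
So (\ref{eq:ell}) says that the tangent planes of $C$ intersect in a uniformly positive way, up to an error controlled by the distance of their base points.

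\begin{thm}\label{thm:main}
Let $C$ be a $(k,L)$-elliptic cycle in $U\subset\R^n$.
\begin{description}
\item[(i)] $\Sing C$ has no accumulation point in $U$. The regular part is of class $C^{1,\beta}$, with $\beta=\beta(n,k)>0$.
\item[(ii)] If $U=\R^n$ and $S$ is compact, then $\#\Sing C\leq K(n,k)\,L^4M(C)^2$.
\item[(iii)] Near a singular point $p$, the set $S\setminus\{p\}$ is a finite disjoint union of punctured disks. On each of them $\xi$ has a limit at $p$, and near $p$ the orthogonal projection onto this limit plane is a finite covering of a punctured disk.
\end{description}
\end{thm}

Let now $\mathcal M$ be a manifold with a smooth oriented distribution $H$ of rank four. An \textit{elliptic structure} on $H$ is a smooth bundle $\mathcal E$ of closed connected surfaces $\mathcal E_x$ in the Grassmannians of oriented $2$-planes of $H_x$, such that every non-zero vector of $T_P\mathcal E_x\subset\mathrm{Hom}(P,H_x/P)$ has positive determinant. For $H=T\mathcal M$ this is Gromov's nonlinear generalization of an almost complex structure \cite{G}. For a contact $5$-manifold and Legendrian planes it is a fully nonlinear elliptic equation of second order in two variables.

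\begin{cor}\label{cor:smooth}
An integral cycle whose tangent planes belong a.e.\ to an elliptic structure is, outside a discrete set, a $C^\infty$ surface with locally constant multiplicity.
\end{cor}

\textbf{Earlier work}. Bellettini \cite{Be1} extended \cite{BR} to contact $5$-manifolds with an almost complex structure whose complex lines are Legendrian. The theorem of \cite{DSS} gives isolated singularities, in any codimension, for $2$-currents that are area-minimizing, semi-calibrated by a $C^{2,\ep}$ form, or links of minimizing cones. An elliptic cycle need not be semi-calibrated for any metric, see example (d) in section \ref{sec:ex}. On the other hand the restriction to rank four is essential here, see example (e).

For elliptic structures, McKay \cite{McK} and Sikorav \cite{Si} study solutions that are already given as parametrized curves. For graphs of Lipschitz maps of the plane, the regularity that follows from positivity of intersections is due to \v Sver\'ak \cite{Sv}. Zhang \cite{Z} recently bounded the genus of a closed simple $J$-holomorphic curve, its branch order and the number of its double points with distinct tangents by a quadratic function of the area. His proof integrates an angular form over the product of the domain with itself, and the proof of (ii) is of the same kind. In \cite{Z} the regularity of the curve is an input. Here it comes out of the integral on the product, and tangential intersections are counted too.

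\medskip

\textbf{The proof}. We use no multivalued graph, no induction on the multiplicity and no center manifold. In section \ref{sec:prel} we complete the tangent planes near a point to a fibration of $S^3$ by great circles. In section \ref{sec:mon} the average linking number of $C$ with these circles takes the place of the mass ratio: it is monotone and close to an integer. This yields a regularity criterion, in terms of a smoothed mass ratio $\Theta(x,r)$. The argument is modelled on the use of the Hopf fibration in \cite{PR} and \cite{Be2}.

In section \ref{sec:two} we count the intersections of $C$ with its translates of size $r$, by integrating a Thom form on $C\times C$. The count controls the gradient of $\Theta(\cdot,r)$ and grows at most like $\log(1/r)$. It follows that $\mathcal H^1(\Sing C)=0$. This step replaces unique continuation; for a single map of the plane compare \cite{KO}. In section \ref{sec:end} we can then localize away from the singular set, the count becomes bounded, and each singular point contributes a definite amount to it.

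The directions normal to $H$ are handled throughout by adding the normal distance to the smoothing scale. This was suggested by Dong's function $\log(|\nabla u|^2+\lambda u^2/2)$ in \cite{D}.

\section{Preliminaries: positively intersecting families of planes}\label{sec:prel}

Until section \ref{sec:ex}, $C$ is a $(k,L)$-elliptic cycle. We may assume $n\geq5$ and, after a dilation, $L=1$. The positive constants $c$, $K$ and $r_0\leq1$ depend only on $n$ and $k$, unless a subscript shows a further dependence, and $a\simeq b$ means $ca\leq b\leq Ka$. Oriented planes are identified with unit simple multivectors, so $\dist(v,P)=|v\wedge P|$. A ball $B_r(p)$ is \textit{admissible} if $p\in S$, $r\leq r_0$ and $\overline{B_r(p)}\subset U$. For standard facts on currents we refer to \cite{F}.

Fix $p\in S$ and let $\mathbb S^\pm$ be the unit sphere of $\Lambda^\pm H_p$. The oriented $2$-planes of $H_p$ are the $2$-vectors $(a^++a^-)/\sqrt2$ with $a^\pm\in\mathbb S^\pm$. The next lemma combines the description of great circle fibrations by Gluck and Warner \cite{GW} with a spherical extension theorem going back to Valentine \cite{V}.

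\begin{lem}\label{lem:E}
There are a set $E=E_p$ of oriented $2$-planes of $H_p$, a probability measure $\sigma$ on $E$ and a $2$-vector $e$ with $|e|\leq1$ such that:
\begin{description}
\item[(a)] $\dist(\xi(y),E)\leq K|y-p|$ and $\langle e,\xi(y)\rangle\geq c$ for $y\in S_0\cap B_{r_0}(p)$;
\item[(b)] $\langle P\wedge P',H_p\rangle\geq c|P-P'|^2$ for $P,P'\in E$;
\item[(c)] each $v\in H_p\setminus\{0\}$ lies in a unique plane $h(v)\in E$, and for all $P\in E$ we have $\dist(v,P)\simeq|v|\,|P-h(v)|$;
\item[(d)] $E$ is compact, and $\sigma\{P':|P'-P|\leq t\}\simeq t^2$ for $P\in E$ and $t\leq1$.
\end{description}
\end{lem}

\begin{proof}[\bf proof of lemma \ref{lem:E}]
For $H$ near $H_p$ choose a rotation of $\R^n$ taking $H$ to $H_p$, smooth in $H$ and equal to the identity for $H=H_p$. It takes $\sqrt2\,\xi^\pm(y)$ to some $a^\pm(y)\in\mathbb S^\pm$ when $H=H_y$. With $k_1=(1+k)/2$, (\ref{eq:ell}) gives
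\[|a^+(x)-a^+(y)|^2\leq k_1^2|a^-(x)-a^-(y)|^2+K_1^2|x-y|^2 .\]
For $r_0$ small and $y\in S_0\cap B_{r_0}(p)$, the vector
\[X(y)=\Big(k_1a^-(y),\;K_1(y-p),\;\sqrt{1-k_1^2-K_1^2|y-p|^2}\Big)\]
lies in the cap $\Gamma$ of unit vectors with last coordinate at least $c_0=\frac12\sqrt{1-k_1^2}$. Thus $f(X(y))=a^+(y)$ is a $1$-Lipschitz map from a subset of $\Gamma$ to $\mathbb S^+$.

Any such map extends to one more point $Y\in\Gamma$. Indeed $tX\mapsto tf(X)$, $t\geq0$, is $1$-Lipschitz, and by Kirszbraun's theorem it has a $1$-Lipschitz extension $\tilde f$ to the whole space, with values in $\Lambda^+H_p$. Taking $t=0$ and $t\to\infty$ in $|\tilde f(Y)-tf(X)|\leq|Y-tX|$ we get
\[|\tilde f(Y)|\leq1,\qquad\langle\tilde f(Y),f(X)\rangle\geq\langle Y,X\rangle .\]
In particular the value $e$ of $\tilde f$ at the pole of $\Gamma$ satisfies $\langle e,f(X)\rangle\geq c_0$. Choose $s\geq0$ with $|\tilde f(Y)+se|=1$. Then $f(Y):=\tilde f(Y)+se$ keeps $f$ $1$-Lipschitz.

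Repeating this along a dense sequence we extend $f$ to $\Gamma$. The map $g(a)=f(k_1a,0,\sqrt{1-k_1^2})$ is $k_1$-Lipschitz from $\mathbb S^-$ to $\mathbb S^+$. Let $E$ consist of the planes $P_a=(g(a)+a)/\sqrt2$ and let $\sigma$ be the image of the normalized area of $\mathbb S^-$. Since $|g(a^-(y))-a^+(y)|\leq K|y-p|$, (a) holds for $r_0$ small. Property (b) follows from (\ref{eq:wedge}), and (d) is clear.

For a unit $u\in H_p$, the contraction $\sqrt2\,\iota_u$ maps both $\Lambda^+H_p$ and $\Lambda^-H_p$ isometrically onto $u^\perp\cap H_p$. The plane orthogonal to $P_a$ is $(g(a)-a)/\sqrt2$. Hence $\dist(u,P_a)=\frac12|a-O_ug(a)|$ for an isometry $O_u:\Lambda^+H_p\to\Lambda^-H_p$. The map $O_ug$ is a contraction of $\mathbb S^-$. If $a_u$ is its fixed point, $|a-O_ug(a)|\simeq|a-a_u|$, which proves (c).
\end{proof}

\begin{lem}\label{lem:iso}
If $B_r(p)$ is admissible and $W\subset B_r(p)$ is a Borel set, then
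\begin{equation}\label{eq:iso}
\mu(W)^{1/2}\leq K\,M(\partial(C\res W)),\qquad\mu(B_r(p))\geq c\,r^2 .
\end{equation}
\end{lem}

\begin{proof}[\bf proof of lemma \ref{lem:iso}]
Suppose that $\partial(C\res W)$ has finite mass. By the isoperimetric inequality it bounds a compactly supported current of mass at most $KM(\partial(C\res W))^2$. This current and $C\res W$ take the same value on the constant form dual to $e$, and that value is at least $c\mu(W)$. For balls, slicing turns this inequality into $\mu(B_s(p))^{1/2}\leq K\frac{d}{ds}\mu(B_s(p))$ for a.e.\ $s$, which gives the lower bound.
\end{proof}

For $x,y\in S_0$ we will always write
\[v=y-x,\qquad\Delta=|\xi(x)-\xi(y)|+|v|,\qquad b=|v\wedge\xi(x)|+|v\wedge\xi(y)|+|v|^2 .\]

\begin{lem}\label{lem:two}
$|v|\Delta\leq Kb$ and $\langle\xi(x)\wedge\xi(y),H_x\rangle\geq c\Delta^2-K|v|^2$.
\end{lem}

\begin{proof}[\bf proof of lemma \ref{lem:two}]
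Both are trivial for $|v|\geq r_0$. Otherwise $\xi(x)\in E_x$, and there is $P\in E_x$ with $|\xi(y)-P|\leq K|v|$. Let $v'$ be the projection of $v$ on $H_x$. If $|v-v'|\geq|v|/2$, then $b\geq|v|/2$. If not, (c) gives
\[|v|\,|\xi(x)-P|\leq K\big(\dist(v',\xi(x))+\dist(v',P)\big)\leq Kb .\]
This proves the first inequality. Simple $2$-vectors satisfy $2\,\xi\wedge\xi'=-(\xi-\xi')\wedge(\xi-\xi')$. So $\xi(x)\wedge\xi(y)=\xi(x)\wedge P+O(|v|\Delta)$, and the second inequality follows from (b).
\end{proof}

\section{Linking numbers - monotonicity - a criterion for regularity}\label{sec:mon}

We work in an admissible ball with center $0$. Write $x=x'+x''$, with $x'\in H_0$ and $x''\perp H_0$. With $E=E_0$, set $h=h(x')$ (any plane of $E$ if $x'=0$) and
\[q(x)=|\xi(x)-h|+\frac{|x''|}{|x|},\qquad\text{so that}\qquad|x\wedge\xi(x)|\leq|x|\,q(x).\]
Since $\xi(x)$ lies in $H_x$, its unit vectors $u$ satisfy $|u''|\leq K|x|$.

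For a.e.\ $r$ the slice $\gamma_r=\partial(C\res B_r)$ is an integral $1$-cycle carried by $S_0\cap\partial B_r$. It is oriented by $\iota_\nu\xi$, where $\nu$ is the normalized projection of $x$ on $\xi(x)$. We call such radii \textit{good}. By the coarea formula $\int\!\int f\,d\|\gamma_r\|\,dr\leq\int f\,d\mu$ for $f\geq0$.

\medskip

\textbf{The average linking number}. For $P\in E$ let $\pi_P$ be the orthogonal projection of $\R^n$ onto $P^\perp\cap H_0\cong\R^2$. We orient the target so that $\det(\pi_P|_{P'})=\langle P\wedge P',H_0\rangle$. The norm of $\pi_P|_{P'}$ is at most $|P-P'|$, and $|\pi_Px|\simeq|x'|\,|P-h|$.

Fix a smooth radial $\psi\geq0$ on $\R^2$, of integral $1$, supported in the unit disk and positive on $\{|w|\leq1/2\}$. Put $\chi(t)=\int_{|w|<t}\psi$. If $\varphi$ is the polar angle, $\lambda=\chi(|w|)\,d\varphi/2\pi$ is smooth and $d\lambda=\psi\,dw_1\wedge dw_2$. For $\ep\geq0$ define
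\[\rho=\sqrt{\ep^2+|x''|^2},\qquad\alpha_{P,\ep}=\chi\Big(\frac{|\pi_Px|}{\rho}\Big)\frac{\pi_P^*d\varphi}{2\pi},\qquad\alpha_\ep=\int_E\alpha_{P,\ep}\,d\sigma(P),\]
with $\chi(\infty)=1$. For $\ep>0$, $\alpha_{P,\ep}$ is the pull-back of $\lambda$ by the smooth map $w=\pi_Px/\rho$. We have $|\alpha_{P,\ep}|\leq K/(|x''|+|\pi_Px|)$. By (c), (d) and dominated convergence, $|\alpha_\ep|\leq K/|x|$ and $\alpha_\ep\to\alpha_0$ at every $x\neq0$.

\begin{lem}\label{lem:mon}
For a suitable $K_0$, the function $N(r)=\gamma_r(\alpha_0)+K_0\,\mu(B_r)$ satisfies, for good radii $s<r$ and all $t\leq r$,
\[N(r)-N(s)\geq c\int_{B_r\setminus B_s}\frac{q^2}{|x|^2}\,d\mu,\qquad N(r)\geq c,\qquad N(r)+\frac{\mu(B_t)}{t^2}\leq K\frac{M(\gamma_r)}{r}.\]
\end{lem}

\begin{proof}[\bf proof of lemma \ref{lem:mon}]
Let $\ep>0$ and $x\in S_0$, and take $P_0\in E$ with $|\xi-P_0|\leq K|x|$. We have
\[d\alpha_{P,\ep}(\xi)=\psi(w)\,\rho^{-2}\det\big((\pi_P-w\otimes d\rho)|_\xi\big),\]
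and $|d\rho|\leq K|x|$ on $\xi$. Choose orthonormal frames of $\xi$ and $P_0$ at distance at most $K|x|$. Where $|w|\leq1$, the matrix above is that of $\pi_P|_{P_0}$ up to $O(|x|)$. By (b) its determinant is at least
\[c|P-P_0|^2-K|x|\,|P-P_0|-K|x|^2\geq c|P-\xi|^2-K|x|^2 .\]

Put $a=\rho/(\rho+|x'|)$. Then $\psi(w)\geq c$ for $|P-h|\leq ca$, and $\psi(w)=0$ for $|P-h|\geq Ka$. Moreover, by (d),
\[\int_{|P-h|\leq ca}|P-\xi|^2\,d\sigma\geq c\,a^2\big(|\xi-h|^2+a^2\big),\]
since $|P-\xi|$ exceeds a small multiple of $|\xi-h|+a$ on half of the domain of integration. Now $a/\rho\simeq(\ep+|x|)^{-1}$, $a\geq c|x''|/|x|$ and $a\geq\ep/(\ep+|x|)$. Integrating in $P$ we find
\[d\alpha_\ep(\xi)+K_0\geq c\,\frac{q^2}{(\ep+|x|)^2}+c\,\frac{\ep^2}{(\ep+|x|)^4}.\]
The integral of the left side on $B_r$ is $\gamma_r(\alpha_\ep)+K_0\mu(B_r)$, which tends to $N(r)$ as $\ep\to0$. Fatou's lemma gives the first inequality, and the lower bound for $\mu(B_\ep)$ in (\ref{eq:iso}) gives the second. The choice $\ep=t$ gives $t^{-2}\mu(B_t)\leq KM(\gamma_r)/r+K\mu(B_r)$. For $r_0$ small, the case $t=r$ lets us absorb the last term, and the third inequality follows.
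\end{proof}

The next lemma plays the role of an epiperimetric inequality. Set
\[\delta(r)^2=r^2+\frac1r\int q^2\,d\|\gamma_r\| .\]

\begin{lem}\label{lem:int}
If $r$ is good and $M(\gamma_r)\leq Ar$, there is an integer $Q$ with
\[|N(r)-Q|\leq K_A\,\delta(r)^2,\qquad Q\leq\frac{M(\gamma_r)}{2\pi r}+K_A\,\delta(r).\]
\end{lem}

\begin{proof}[\bf proof of lemma \ref{lem:int}]
We may assume that $\delta=\delta(r)$ is small in terms of $A$, since otherwise $Q=0$ will do. By lemma \ref{lem:mon}, $\mu(B_r)\leq K_A\delta^2$. By \cite[4.2.25]{F}, $\gamma_r$ is a sum of closed Lipschitz curves $\Gamma_i$ whose lengths $l_i$ add up to $M(\gamma_r)$. We parametrize them by arc length. Since $|\nu-x/r|\leq Kq$,
\[|\dot\Gamma_i-X|\leq Kq,\qquad\text{where }X=\iota_{x/r}h .\]

\textsl{Short loops.} Let $l_i\leq c_1r$, with $c_1$ small. Either $q\geq|x''|/r\geq1/2$ on all of $\Gamma_i$, or $|x''|\leq3r/4$ on all of $\Gamma_i$. In the second case $h$ is $K/r$-Lipschitz on the loop by (c), so $X$ stays within $Kc_1$ of a constant vector $X_0$. As the loop is closed,
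\[l_i=\int_{\Gamma_i}\langle\dot\Gamma_i,\dot\Gamma_i-X_0\rangle\leq K\int_{\Gamma_i}q+Kc_1l_i .\]
In both cases $l_i\leq K\int_{\Gamma_i}q^2$. So the short loops have total length at most $Kr\delta^2$, and they contribute $O(\delta^2)$ to $\gamma_r(\alpha_0)$.

\textsl{Long loops.} There are at most $A/c_1$ others. Each contains a point where $q\leq K\delta$, and $|\dot\Gamma_i''|\leq Kr$. Hence $|x''|\leq K_A\delta r$ on $\Gamma_i$. By (c),
\[|y'|\,|h(y')-h(x')|\leq K\dist(y'-x',h(x')).\]
So along $\Gamma_i$, or any unit speed curve tangent to $\xi$ on which $|x''|\le|x|/2$,
\begin{equation}\label{eq:speed}
|\dot h|\leq Kq/|x| .
\end{equation}
Since $\int_{\Gamma_i}q\leq K_A\delta r$, the plane $h$ stays within $K_A\delta$ of a fixed $P_i\in E$. Thus $\Gamma_i$ stays within $K_A\delta r$ of its orthogonal projection $\overline\Gamma_i$ on $P_i$. The winding number $Q_i$ of $\overline\Gamma_i$ around $0$ therefore satisfies $|Q_i|\leq l_i/2\pi r+K_A\delta$.

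Suppose $|P-P_i|\geq K'_A\delta$, with $K_A'$ large. On $\Gamma_i$, $|\pi_Px|$ then exceeds both $|x''|$ and $|\Gamma_i-\overline\Gamma_i|$. So $\int_{\Gamma_i}\alpha_{P,0}$ is the winding number of $\pi_P\Gamma_i$, which is that of $\pi_P\overline\Gamma_i$. It equals $Q_i$ because $\det(\pi_P|_{P_i})>0$.

The remaining planes $P$ have measure at most $K_A\delta^2$. Since $|\alpha_{P,0}(\dot\Gamma_i)|\leq|\xi-P|/|\pi_Px|$, their contribution is bounded by
\[K\int_{\Gamma_i}\int_{|P-h|\leq K_A\delta}\frac{q+|P-h|}{r\,|P-h|}\,d\sigma\leq\frac{K_A}{r}\int_{\Gamma_i}(q\delta+\delta^2)\leq K_A\delta^2 .\]
Hence $|\int_{\Gamma_i}\alpha_0-Q_i|\leq K_A\delta^2$, and we take $Q=\sum Q_i$.
\end{proof}

\textbf{A criterion for regularity}. The mass ratio is not monotone, so we average it over many scales. Let $\ep_0=\ep_0(n,k)>0$ be small. Choose a smooth non-increasing $\zeta\geq0$ on $[0,\infty)$, constant near $0$ and zero on $[1,\infty)$, such that $\eta=\zeta^2$ satisfies
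\[\int_0^12\pi t\,\eta(t)\,dt=1,\qquad t^2\eta(t)\leq\ep_0 .\]
This is possible because $\int_0^1dt/t=\infty$. Set
\[\eta_r(v)=r^{-2}\eta(|v|/r),\qquad\Theta(x,r)=\int\eta_r(y-x)\,d\mu(y).\]
The function $\Theta$ is smooth in $x$, and $\Theta(x,r)\to\theta(x)$ as $r\to0$ for $\mu$-a.e.\ $x$.

\begin{thm}\label{thm:reg}
There are $\kappa,\beta\in(0,1/2)$, depending on $n$ and $k$, with the following property. Assume that $\theta=1$ a.e., that $B_{2r}(x)$ is admissible and that $\Theta(x,r)\leq3/2$. Then $S\cap B_{\kappa r}(x)$ is a $C^{1,\beta}$ graph made of regular points, on which $|\xi(y)-\xi(z)|\leq K(|y-z|/r)^\beta$. Moreover $\Theta(x,\kappa r)\leq5/4$.
\end{thm}

\begin{proof}[\bf proof of theorem \ref{thm:reg}]
\textsl{Step 1: a radius at which $N\leq3/2$.} Let $y\in S\cap B_{\kappa_1r}(x)$ and $r'=0.99\,r$. Since $\eta$ is non-increasing and constant near $0$, for $\kappa_1$ small we have $\eta(|z-y|/r')\leq\eta(|z-x|/r)$ for all $z$. Hence $\Theta(y,r')\leq1.6$.

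Move the origin to $y$. The mean of $M(\gamma_s)/2\pi s$ for the probability measure $2\pi s\,r'^{-2}\eta(s/r')\,ds$ is at most $1.6$. So, for $\kappa_2$ small, the set $\mathcal G$ of good radii $s\in(\kappa_2r,r')$ with $M(\gamma_s)/2\pi s\leq1.8$ has probability at least $1/10$. Therefore $\int_{\mathcal G}ds/s\geq1/(20\pi\ep_0)$. On the other hand, lemma \ref{lem:mon} applied at radii of $\mathcal G$ gives
\[\int_{\mathcal G}\delta(s)^2\,\frac{ds}s\leq1+\int_{B_{\sup\mathcal G}}\frac{q^2}{|z|^2}\,d\mu(z)\leq K,\]
with $K$ independent of $\ep_0$. Thus some $s_0\in\mathcal G$ has $\delta(s_0)^2\leq K\ep_0$, and we may assume that all the radii $s_j=2^{-j}s_0$ are good. For $\ep_0$ small, lemma \ref{lem:int} gives $Q\leq1$ and $N(s_0)\leq3/2$. This fixes $\ep_0$ and $\eta$.

\textsl{Step 2: decay.} By lemma \ref{lem:mon}, $\mu(B_s)\leq Ks^2$ for $s\leq s_0$. Put $N_j=N(s_j)$. There is a good $t_j\in(s_{j+1},s_j)$ with $M(\gamma_{t_j})\leq Kt_j$ and $\delta(t_j)^2\leq K(N_j-N_{j+1})+K4^{-j}$. By lemma \ref{lem:int},
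\[\dist(N(t_j),\Z)\leq K(N_j-N_{j+1})+K4^{-j}.\]
So $\lim N_j$ is an integer in $[c,3/2]$, hence equal to $1$. It follows that $N_{j+1}-1\leq K(N_j-N_{j+1})+K4^{-j}$, and then $N_j-1\leq K2^{-4\beta j}$ for some $\beta\in(0,1/2)$. By lemma \ref{lem:mon}, for $y\in S\cap B_{\kappa_1r}(x)$ and $s\leq\kappa_2r$,
\begin{equation}\label{eq:decay}
\mu(B_s(y))\simeq s^2,\qquad\int_{B_s(y)}\frac{|(z-y)\wedge\xi(z)|^2}{|z-y|^4}\,d\mu(z)\leq K\Big(\frac sr\Big)^{4\beta}.
\end{equation}

\textsl{Step 3: the graph.} From (\ref{eq:decay}) and $|v|\Delta\leq Kb$ we get
\[\iint_{B_s\times B_s}|\xi(y)-\xi(z)|^2\,d\mu\,d\mu\leq Ks^4(s/r)^{4\beta}\]
for all balls $B_s\subset B_{cr}(x)$ centered on $S$. By Campanato's criterion, $\xi$ has a representative on $S\cap B_{cr}(x)$, for a smaller $c$, with $|\xi(y)-\xi(z)|\leq K(|y-z|/r)^{2\beta}$.

Let $y,z\in S\cap B_{4\kappa r}(x)$, $s=|z-y|$ and $d=|(z-y)\wedge\xi(y)|$. The ball $B_{d/2}(z)$ is at distance $d/2$ from the plane $y+\xi(y)$. So (\ref{eq:decay}) gives
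\[c\,d^4\leq\int_{B_{2s}(y)}|(z_1-y)\wedge\xi(y)|^2\,d\mu(z_1)\leq Ks^4(s/r)^{4\beta},\]
that is $d\leq Ks(s/r)^\beta$. Hence $S\cap B_{4\kappa r}(x)$ lies in a graph over $x+\xi(x)$ with Lipschitz constant $K\kappa^\beta$. The projection of this piece of $C$ is non-zero and has no boundary in the disk of radius $2\kappa r$. By the constancy theorem $S$ contains the whole graph over that disk, and the bound for $d$ shows that the graph is $C^{1,\beta}$. Finally $\theta=1$ and $\eta$ is non-increasing, so $\Theta(x,\kappa r)\leq1+K\kappa^{2\beta}\leq5/4$ for $\kappa$ small.
\end{proof}

When $\theta=1$ a.e., we have $\Theta(x,r)\to1$ locally uniformly on the regular part. That part is therefore of class $C^{1,\beta}$.

\section{First part of the proof of theorem \ref{thm:main}: intersecting the cycle with its translates}\label{sec:two}

Double integrals are taken with respect to $\mu\times\mu$. We consider two situations.

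In the \textit{local case}, $V=B_R(p)$ with $B_{5R}(p)$ admissible, $\phi\in C^\infty_c(V;[0,1])$ and $A=KR^{-2}\mu(B_{5R}(p))$. In the \textit{compact case}, that of theorem \ref{thm:main} (ii), $V=\R^n$, $\phi\equiv1$ and $A=KM(C)$.

Apply lemma \ref{lem:mon} around $x\in S\cap V$ at a suitable radius in $(2R,4R)$, with $R=r_0/5$ in the compact case. We obtain $\mu(V)\leq A$ and
\begin{equation}\label{eq:A}
\mu(V\cap B_t(x))\leq At^2\ \text{ for all }t>0,\qquad\int_V\frac{|v\wedge\xi(y)|^2}{|v|^4}\,d\mu(y)\leq A .
\end{equation}
Consequently, for $0<r\leq1$ and every Borel set $W\subset V$,
\begin{equation}\label{eq:R}
\iint_{W\times W}\mathcal R_r\leq KA\,\mu(W),\qquad\text{where }\mathcal R_r=\frac{r^2}{(r+|v|)^4}+\frac{b^2}{|v|^4}\geq1 .
\end{equation}

\textbf{A Thom form}. Let $\mathbb G$ be the Grassmannian of oriented $4$-planes of $\R^n$ and $\mathbb V=\{(H,Z):H\in\mathbb G,\ Z\in H\}$ the tautological bundle. Let $p_H$ be the orthogonal projection on $H$. We identify $T_{(H,Z)}\mathbb V$ with $T_H\mathbb G\oplus H$ through $(\dot H,\dot Z)\mapsto(\dot H,p_H\dot Z)$, and write $\mathrm{vol}$ for the volume form of the second summand. Fix a smooth radial $\Psi\geq0$ on $\R^4$, of integral $1$, supported in $\{|Z|<1\}$ and positive on $\{|Z|\leq1/2\}$.

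There is a closed $4$-form on $\mathbb V$, supported in $\{|Z|<1\}$, of the form
\begin{equation}\label{eq:thom}
\tau=\Psi(Z)\,\mathrm{vol}+\tau_2+\tau_4,
\end{equation}
where $\tau_j$ has degree $j$ in $\dot H$. To see this, take a Thom form, that is a closed $4$-form supported in $\{|Z|<1\}$ with integral $1$ on each fiber \cite[\S6]{BT}, and average it over $O(n)$. Its restriction to the fibers is now radial. We make it equal to $\Psi\,\mathrm{vol}$ by adding $d(f(|Z|)\,\iota_Z\mathrm{vol})$ for a suitable $f$, which keeps the invariance. The reflection in $H$ fixes $(H,Z)$, and acts as $-1$ on $T_H\mathbb G$ and as $+1$ on $H$. So the terms of odd degree in $\dot H$ vanish.

For $x,y\in S$ and $0<r\leq1$ we now put $v'=p_{H_x}v$, $v''=v-v'$ and
\[\rho=\sqrt{4r^2+|v''|^2},\qquad Z=\frac{v'}\rho,\qquad\Xi_r(x,y)=(H_x,Z)\in\mathbb V,\qquad G_r=\Psi(Z)\frac{\Delta^2}{\rho^4}.\]
Observe that
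\begin{equation}\label{eq:G}
\rho\simeq r+|v|\ \text{ where }|Z|\leq1,\qquad G_r\geq c\,\Delta^2/r^4\ \text{ where }|v|\leq r .
\end{equation}
The map $\Xi_r$ is locally Lipschitz. We pull back forms by its tangential differential on the $4$-cycle $C\times C$, and we identify $\Xi_r^*\tau$ with its value on the tangent plane $\xi(x)\times\xi(y)$.

\begin{lem}\label{lem:point}
Almost everywhere,
\begin{equation}\label{eq:pos}
c\,G_r-K\mathcal R_r\leq\Xi_r^*\tau\leq KG_r+K\mathcal R_r,\qquad|\Xi_1^*\tau|\leq K .
\end{equation}
Where $|v|\leq1$ and $|Z|\leq1$ we also have
\begin{equation}\label{eq:trans}
|\Xi_r^*(\iota_Z\tau)|\leq K\,\Psi(Z)\,b\Delta\,\rho^{-4}+K\rho^{-1}.
\end{equation}
\end{lem}

\begin{proof}[\bf proof of lemma \ref{lem:point}]
We may assume $|Z|\leq1$. Let $(\dot x,\dot y)$ be a tangent vector of length at most $2$. Since $\dot x\in H_x$ and $\dot y\in H_y$, the derivatives of $v''$ and of $\rho$ are $O(|v|)$. Hence $|\dot H|\leq K$ and
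\[T(\dot x,\dot y):=\rho\,p_{H_x}\dot Z=p_{H_x}(\dot y-\dot x)+O(|v|).\]
If $|v|\geq1$ or $r=1$, the differential of $\Xi_r$ and $G_r$ are bounded and (\ref{eq:pos}) is clear. Let now $|v|\leq1$.

Choose positive orthonormal frames $e_1,e_2$ of $\xi(x)$ and $f_1,f_2$ of $\xi(y)$ with $|e_i-f_i|\leq K\Delta$. The vectors $(e_1,0)$, $(e_2,0)$, $(e_1,f_1)$, $(e_2,f_2)$ form a basis of determinant $1$ of the tangent plane, and
\[T(e_i,0)=-e_i+O(|v|),\qquad T(e_i,f_i)=f_i-e_i+O(|v|)=O(\Delta).\]
So $|\det T|\leq K\Delta^2$ and, by lemma \ref{lem:two},
\[\det T=\langle\xi(x)\wedge\xi(y),H_x\rangle+O(|v|\Delta)\geq c\Delta^2-K|v|^2 .\]
By (\ref{eq:thom}), $\Xi_r^*\tau=\Psi\rho^{-4}\det T+O(\rho^{-2})$. Since $|v|\leq K\rho$, all the errors are $O(\rho^{-2})$. As $|v''|\leq b$, we have $\rho^{-2}=(4r^2+|v''|^2)\rho^{-4}\leq K\mathcal R_r$, and (\ref{eq:pos}) follows.

The term $\iota_Z\tau_2$ contributes $O(\rho^{-1})$ to (\ref{eq:trans}), and $\iota_Z\tau_4=0$. What is left is $\Psi\rho^{-4}\,\mathrm{vol}(v',T\cdot,T\cdot,T\cdot)$, evaluated on three of the four basis vectors. If these include both $(e_i,f_i)$, the volume is at most $K|v|\Delta^2\leq Kb\Delta$. Otherwise they include both $(e_i,0)$, and it is at most $K(|v'\wedge\xi(x)|+|v|^2)\Delta\leq Kb\Delta$.
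\end{proof}

\textbf{The intersection number}. Set $\Phi(x,y)=\phi(x)\phi(y)$ and
\[I_\phi(r)=\iint\Phi^2\,\Xi_r^*\tau,\qquad F_\phi(r)=\iint\Phi^2\,G_r .\]
For a cycle in $\R^4$, $I_\phi(r)$ is an average of the localized intersection numbers of $C$ with its translates of size at most $2r$. If $\phi$ vanishes outside $W\subset V$, (\ref{eq:R}) and (\ref{eq:pos}) give
\begin{equation}\label{eq:IF}
c\,F_\phi-KA\mu(W)\leq I_\phi\leq KF_\phi+KA\mu(W).
\end{equation}
Below, $K_\phi$ may depend on $\phi$ and on $C$, but not on $r$.

\begin{lem}\label{lem:growth}
In the compact case $F_\phi(r)\leq KM(C)^2$. In the local case $F_\phi(r)\leq K_\phi\log(2/r)$. If moreover $\theta=1$ a.e.\ and the support of $d\phi$ contains no singular point, then $I_\phi(r)$ has a finite limit as $r\to0$, and $F_\phi$ is bounded.
\end{lem}

\begin{proof}[\bf proof of lemma \ref{lem:growth}]
The form $\tau$ is closed and $r\,\partial_rZ=-4r^2Z/\rho^2$. Stokes' theorem for Lipschitz maps on $[r_1,r_2]\times C\times C$ gives, for a.e.\ $r$,
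\[r|I_\phi'(r)|\leq\iint\frac{4r^2}{\rho^2}\,\big|d(\Phi^2)\wedge\Xi_r^*(\iota_Z\tau)\big| .\]
In the compact case we get $I_\phi(r)=I_\phi(1)\leq KM(C)^2$, and (\ref{eq:IF}) concludes.

In the local case $|v|\leq1$. By (\ref{eq:trans}), (\ref{eq:G}), (\ref{eq:A}) and the Cauchy-Schwarz inequality,
\[r|I'_\phi(r)|\leq K\sqrt{F_\phi(r)\,m(r)}+K_\phi\,r,\qquad m(r)=\iint|d\Phi|^2\frac{r^4b^2}{(r+|v|)^8}.\]
By (\ref{eq:IF}) we can add a constant to $I_\phi$ and obtain a function $J\geq1+cF_\phi$. Then
\begin{equation}\label{eq:ode}
r\,|(\sqrt J)'|\leq K\sqrt{m}+K_\phi\,r .
\end{equation}
Integrating first in $r$ and using (\ref{eq:R}),
\begin{equation}\label{eq:m}
\int_0^1m_0(r)\frac{dr}r\leq K\iint_{V\times V}\frac{b^2}{|v|^4}<\infty,\qquad\text{where }m_0(r)=\iint_{V\times V}\frac{r^4b^2}{(r+|v|)^8}.
\end{equation}
Since $m\leq K_\phi m_0$, (\ref{eq:ode}) and the Cauchy-Schwarz inequality give $J(r)\leq K_\phi\log(2/r)$.

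Under the last assumption, on the support of $d\Phi$ one of the points $x,y$ lies in a fixed compact subset of the regular part. That part is $C^{1,\beta}$ and open in $S$, so $b\leq K_\phi|v|^{1+\beta}$ there. By (\ref{eq:A}), $m(r)\leq K_\phi r^{2\beta}$. Then (\ref{eq:ode}) shows that $J$ converges.
\end{proof}

\textbf{The gradient of the mass ratio}. Let $\nabla$ be the tangential gradient on $C$. Let $V'$ be an open set compactly contained in the interior of $\{\phi=1\}$.

\begin{lem}\label{lem:grad}
For $r$ small,
\[\int_{V'\cap\{\Theta(\cdot,r)\leq3/2\}}|\nabla\Theta(\cdot,r)|^2d\mu\leq KF_\phi(r),\qquad\int_{V'}|\nabla\Theta(\cdot,r)|\,d\mu\leq K\sqrt{F_\phi(r)\,m_0(r)} .\]
\end{lem}

\begin{proof}[\bf proof of lemma \ref{lem:grad}]
Let $x\in S_0\cap V'$ and $\xi(x)=e_1\wedge e_2$ with $e_1,e_2$ orthonormal. Since $\partial C=0$, the integral of $\langle D\eta_r(v)\wedge e_2,\xi(y)\rangle$ in $y$ vanishes. Therefore
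\[\partial_{e_1}\Theta(x,r)=-\int\langle D\eta_r(v)\wedge e_2,\;\xi(x)-\xi(y)\rangle\,d\mu(y).\]
From $\eta=\zeta^2$ we get $|D\eta_r|\leq Kr^{-2}\sqrt{\eta_r}$, and so
\[|\nabla\Theta|^2\leq K\,\Theta\,r^{-4}\int_{B_r(x)}\Delta^2\,d\mu .\]
Also, $D\eta_r(v)$ equals $v$ times a factor bounded by $Kr^{-4}$. Split $v$ into its parts tangent and normal to $\xi(x)$, and use $\langle\xi(x),\xi(x)-\xi(y)\rangle\leq\Delta^2/2$. This gives $|\langle v\wedge e_2,\xi(x)-\xi(y)\rangle|\leq|v|\Delta^2+b\Delta\leq Kb\Delta$, hence
\[|\nabla\Theta|\leq Kr^{-4}\int_{B_r(x)}b\Delta\,d\mu .\]
Integrate the two bounds in $x$ and use (\ref{eq:G}).
\end{proof}

By (\ref{eq:m}), $m_0(r_j)\log(2/r_j)\to0$ along some sequence $r_j\to0$. Lemmas \ref{lem:growth} and \ref{lem:grad} then give
\begin{equation}\label{eq:key}
\int_{V'}|\nabla\Theta(\cdot,r_j)|\,d\mu\longrightarrow0 .
\end{equation}

\textbf{Reduction to multiplicity one}. The functions $f_j=1/\max\{1,\Theta(\cdot,r_j)\}$ converge boundedly a.e.\ to $1/\theta$. By (\ref{eq:key}) the mass of $\partial(C\res f_j)$ in $V'$ tends to $0$. Every point of $S$ lies in some $V'$, so $C\res(1/\theta)$ has no boundary in $U$. It is an elliptic cycle of multiplicity one, with the same support as $C$ and no larger mass. By the constancy theorem it has the same regular points. So \textit{from now on we assume $\theta=1$ a.e.}

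\begin{lem}\label{lem:H1}
$\mathcal H^1(\Sing C)=0$.
\end{lem}

\begin{proof}[\bf proof of lemma \ref{lem:H1}]
We follow the usual proof of the boxing inequality. Let $\mathcal K\subset V'\cap\Sing C$ be compact, and let $s_0$ be such that the balls $B_{s_0}(z)$, $z\in\mathcal K$, are admissible and contained in $V'$. By (\ref{eq:key}) and the coarea formula there are $t_j\in(5/4,3/2)$ such that the open sets $W_j=V'\cap\{\Theta(\cdot,r_j)>t_j\}$ satisfy
\[\|\partial(C\res W_j)\|(V')\to0 .\]
Since $\theta=1$ a.e., $\mu(W_j)\to0$. By theorem \ref{thm:reg}, $\mathcal K\subset W_j$ for $j$ large.

Fix a small $c_1$, a large $j$ and $z\in\mathcal K$. The inequality $\mu(W_j\cap B_s(z))\geq c_1s^2$ holds for small $s$ by (\ref{eq:iso}), and it fails for $s=s_0$. So there is $s\leq s_0/2$ for which it holds at $s$ and fails at $2s$. Apply (\ref{eq:iso}) to $W_j\cap B_{s'}(z)$, with $s'\in(s,2s)$ chosen by slicing:
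\[\sqrt{c_1}\,s\leq K\,\|\partial(C\res W_j)\|(B_{2s}(z))+4Kc_1s .\]
For $c_1$ small the last term is absorbed. Vitali's covering lemma now bounds the Hausdorff content $\mathcal H^1_\infty(\mathcal K)$ by $K\|\partial(C\res W_j)\|(V')$, which tends to $0$.
\end{proof}

\section{End of the proof: non-accumulation of singularities}\label{sec:end}

By lemma \ref{lem:H1}, almost every small sphere around a given point misses the closed set $\Sing C$. So each point of $S$ has \textit{clean} cut-off functions of arbitrarily small support: they equal $1$ near the point, and the support of $d\phi$ contains no singular point.

\begin{lem}\label{lem:atom}
If $\phi=1$ near a singular point $z$, then $\limsup_{r\to0}F_\phi(r)\geq c$.
\end{lem}

\begin{proof}[\bf proof of lemma \ref{lem:atom}]
Take an admissible ball $B$ centered at $z$, compactly contained in the interior of $\{\phi=1\}$, with $\partial B\cap\Sing C=\emptyset$. For $j$ large put
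\[\Theta_j=\Theta(\cdot,\kappa^j),\qquad a_j=\mu(B\cap\{\Theta_j>3/2\}).\]
Since $z$ is singular, theorem \ref{thm:reg} gives the two inclusions
\[S\cap B_{\kappa^{j+1}}(z)\subset\{\Theta_j>3/2\},\qquad S\cap B\cap\{\Theta_{j+1}>5/4\}\subset\{\Theta_j>3/2\}.\]
By the first, $a_j\geq c\,\kappa^{2j}$.

On $S\cap\partial B$ we have $\Theta_{j+1}<5/4$ for $j$ large. So for a.e.\ $t\in(5/4,3/2)$ the boundary of $C\res(B\cap\{\Theta_{j+1}>t\})$ is just the slice of $C\res B$ by $\Theta_{j+1}$ at level $t$. We apply (\ref{eq:iso}) and integrate in $t$. By the second inclusion and lemma \ref{lem:grad},
\[a_{j+1}^{1/2}\leq K\int_{B\cap\{5/4<\Theta_{j+1}<3/2\}}|\nabla\Theta_{j+1}|\,d\mu\leq K\,a_j^{1/2}\,F_\phi(\kappa^{j+1})^{1/2}.\]
If $K^2\limsup F_\phi<\kappa^2$, this would force $a_j=o(\kappa^{2j})$, a contradiction.
\end{proof}

\begin{proof}[\bf proof of theorem \ref{thm:main}, (i) and (ii)]
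Let $\phi$ be a clean cut-off function around a point of $S$, or $\phi\equiv1$ in the compact case. Let $z_1,\dots,z_l$ be distinct singular points in the interior of $\{\phi=1\}$. Choose clean cut-off functions $\phi_i$ around them, with disjoint supports $W_i\subset\{\phi=1\}$. We can make $A\mu(W_i)$ as small as we like.

By lemma \ref{lem:growth} each $I_{\phi_i}(r)$ converges as $r\to0$. By lemma \ref{lem:atom} and the left inequality in (\ref{eq:IF}), the limit is at least $c$. The right inequality then gives $\liminf F_{\phi_i}\geq c$, with a new $c$ that still depends only on $n$ and $k$. Since $\sum_iF_{\phi_i}\leq F_\phi$,
\[l\leq K\liminf_{r\to0}F_\phi(r).\]
By lemma \ref{lem:growth} the right side is finite, and it is at most $KM(C)^2$ in the compact case. The dilation that made $L=1$ multiplied the mass by $L^2$, which gives the factor $L^4$.
\end{proof}

\textbf{The cycle near a singular point}. In the next proof the constants may depend on $C$.

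\begin{proof}[\bf proof of theorem \ref{thm:main}, (iii)]
Let $0$ be singular, and let $R$ be so small that $\Sigma=S\cap B_R\setminus\{0\}$ is regular. We use the notation of section \ref{sec:mon}. By lemma \ref{lem:growth} and (\ref{eq:G}), the integral of $r^{-4}|\xi(x)-\xi(y)|^2$ over the pairs of $\Sigma$ with $|v|\leq r$ stays bounded as $r\to0$. On a planar domain, such a bound implies that the function is in $W^{1,2}$, with energy controlled by the lower limit \cite{BBM}. Applying this in disjoint graphical charts we get
\begin{equation}\label{eq:curv}
\int_\Sigma|\nabla\xi|^2\,d\mu<\infty .
\end{equation}

For $x\in\Sigma$ near $0$, let $s(x)\leq|x|/2$ be the largest radius such that $|\xi-\xi(x)|\leq1/100$ on the intrinsic ball of $\Sigma$ with center $x$ and radius $s(x)$. This ball contains a graph of small slope over the tangent disk of radius $s(x)/2$. The graph is itself an elliptic cycle in $B_{s(x)/2}(x)$, and theorem \ref{thm:reg} applies to it. So $\xi$ satisfies a uniform scaled H\"older estimate on a graph of size $c\,s(x)$ around $x$.

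We claim that $s(x)\geq c|x|$ near $0$. Otherwise there are $x_j\to0$ with $s(x_j)/|x_j|\to0$. We may assume that $s\geq s(x_j)/2$ within intrinsic distance $2s(x_j)$ of $x_j$. Indeed, we can repeatedly move to a point violating this; the total displacement is at most $4s(x_j)$, and the process stops because $s$ has a positive lower bound on compact subsets of $\Sigma$. By maximality of $s(x_j)$, $\xi$ changes by $1/100$ along a path of length at most $s(x_j)$ from $x_j$. The path is covered by a bounded number of graphs of size $\simeq s(x_j)$. After rescaling, $\xi$ is uniformly H\"older on them, and its energy tends to $0$ by (\ref{eq:curv}). So its oscillation on each tends to $0$, a contradiction.

Step 2 of the proof of theorem \ref{thm:reg} applies at $0$ for small radii, with the integer $\lim N$ in place of $1$. It gives $\int_{B_s}q^2|x|^{-2}d\mu\leq Ks^\gamma$ for some $\gamma>0$. By the claim, $|x\wedge\xi|/|x|$ is uniformly H\"older at scale $|x|$ on the graph through $x$. The integral bound therefore yields $|x\wedge\xi(x)|\leq K|x|^{1+\gamma}$, for a smaller $\gamma\in(0,1)$. By (a) and (c) of lemma \ref{lem:E},
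\[q(x)\leq K\,|x\wedge\xi(x)|/|x|+K|x|\leq K|x|^\gamma .\]

Thus, for $R$ small, $|x|$ is a proper submersion of $\Sigma$ onto $(0,R)$, and $\Sigma$ is a finite union of punctured disks. By (\ref{eq:speed}), $|\nabla h|\leq K|x|^{\gamma-1}$ on $\Sigma$. We integrate this along almost radial curves, and along level circles of length at most $K|x|$, which exist in every dyadic range. It follows that $h$, and with it $\xi$, has a limit $P$ on each disk. There $\dist(x,P)=o(|x|)$. So near $0$ the projection on $P$ is a proper local homeomorphism onto a punctured disk, that is a finite covering.
\end{proof}

\section{Legendrian cycles, smooth structures and examples}\label{sec:ex}

\begin{proof}[\bf proof of theorem \ref{thm:sphere}]
Let $H_x=(\C x)^\perp$ with its complex orientation, and $\Omega_x=\iota_x(dz^1\wedge dz^2\wedge dz^3)$. The K\"ahler form of $H_x$, $\mathrm{Re}\,\Omega_x$ and $\mathrm{Im}\,\Omega_x$ form an orthogonal basis of $\Lambda^+H_x$, and each has norm $\sqrt2$. A Legendrian plane therefore has $\xi^+=\frac12\mathrm{Re}(e^{-i\vartheta}\Omega_x)$.

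Put $d^\pm=|\xi^\pm(x)-\xi^\pm(y)|$. The difference $\xi^\pm(x)-\xi^\pm(y)$ lies within $K|x-y|$ of $\Lambda^\pm H_x$. Hence
\[\sqrt2\,d^+\leq|e^{i\vartheta(x)}-e^{i\vartheta(y)}|+K|x-y|,\]
\[|\xi(x)-\xi(y)|\leq\sqrt2\max\{d^+,d^-\}+K|x-y| .\]
With (\ref{eq:phase}) we get $d^+\leq k\max\{d^+,d^-\}+K(1+L)|x-y|$. So $C$ is an elliptic cycle in $\R^6$ with constants $k$ and $K(1+L)/(1-k)$, and theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[\bf proof of corollary \ref{cor:smooth}]
We work in a relatively compact coordinate ball with the euclidean metric. By (\ref{eq:wedge}), the condition on $T\mathcal E_x$ says that $|da^+|<|da^-|$ on $\mathcal E_x\subset\mathbb S^+\times\mathbb S^-$. So $\mathcal E_x$ covers $\mathbb S^-$, and is the graph of a smooth map $g_x:\mathbb S^-\to\mathbb S^+$ with $\|dg_x\|\leq k_0<1$. For the chordal distances $g_x$ has Lipschitz constant at most $\sin(k_0\pi/2)<1$. Since $g_x$ is smooth in $x$, the cycle is elliptic and theorem \ref{thm:main} applies.

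Near a regular point take coordinates $(s,t,w,a)\in\R\times\R\times\R^2\times\R^{n-4}$ in which, at the origin, $H$ is $\{a=0\}$ and the tangent plane is $\{w=a=0\}$. The cycle is a $C^{1,\beta}$ graph that solves a system
\[\partial_tw=f(s,t,w,a,\partial_sw),\qquad da=\Lambda(s,t,w,a)(ds,dt,dw),\]
with $f$ and $\Lambda$ smooth. The derivative of $f$ in its last argument has no real eigenvalue, because no tangent vector to $\mathcal E_x$ has rank one. So the first equation is elliptic. If $w,a\in C^{l,\beta}$ with $l\geq1$, difference quotients and Schauder estimates give $w\in C^{l+1,\beta}$. The second equation then gives $a\in C^{l+1,\beta}$.
\end{proof}

Special Legendrian planes form an elliptic structure with $g_x$ constant. So the corollary contains the theorem of \cite{BR}.

\medskip

\textbf{(a) The threshold $k=1$}. Let $C$ be the sum of the links of the Lagrangian planes $\Pi_1=\R^3$ and $\Pi_2=\R^2\oplus i\R$. It is singular along a circle. The phases are $1$ and $i$, and for $x\in\Pi_1$ and $y\in\Pi_2$
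\begin{equation}\label{eq:planes}
|\Pi_1-\Pi_2|=|x\wedge\xi(x)-y\wedge\xi(y)|\leq|\xi(x)-\xi(y)|+|x-y| .
\end{equation}
Since $|1-i|=|\Pi_1-\Pi_2|$, (\ref{eq:phase}) holds with $k=L=1$.

\medskip

\textbf{(b) H\"older phase}. A neighbourhood of $S^2=\R^3\cap S^5$ is contactomorphic to a neighbourhood of the zero section in the space of $1$-jets on $S^2$. Let $C$ be the sum of $S^2$ and of the $1$-jet of $\ep\,(x_1)_+^m$, with $m\geq3$ and $\ep$ small. The circle $\{x_1=0\}$ is singular. On the second sheet the phase is Lipschitz and differs from $1$ by at most $K_m(x_1)_+^{m-2}$. The distance to the first sheet is at least $c_{m,\ep}(x_1)_+^{m-1}$. So the phase of $C$ is H\"older continuous with exponent $(m-2)/(m-1)$.

\medskip

\textbf{(c) Quadratic growth}. For a line $\ell\subset\R^3$, the plane $\ell\oplus i\ell^\perp$ is Special Lagrangian for a suitable orientation. The planes of two distinct lines meet in the line $i(\ell+\ell')^\perp$. Take $d$ lines, no three of them coplanar. The sum of the $d$ links has mass $4\pi d$ and exactly $d(d-1)$ singular points.

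\medskip

\textbf{(d) A cycle that is not semi-calibrated}. Take $0\leq s_1<\dots<s_4<\pi$ and $0\leq t_1<\dots<t_4<\pi$ such that the lines $e^{is_j}\R$ and the lines $e^{-it_j}\R$ have different cross-ratios. Put $P_j=e^{is_j}\R\oplus e^{-it_j}\R$ and $\Pi_j=\R\oplus P_j$. For $j\neq l$,
\[|\Pi_j-\Pi_l|^2-|e^{i\vartheta_j}-e^{i\vartheta_l}|^2=2\sin(s_j-s_l)\sin(t_j-t_l)>0 .\]
As in (\ref{eq:planes}), the sum of the four links satisfies (\ref{eq:phase}) with some $k<1$. Suppose that it is semi-calibrated by a continuous form for a continuous metric. The planes calibrated by a $2$-form at a point are complex lines of a complex structure on a subspace. So $P_1,\dots,P_4$, the tangent planes at $(1,0,0)$, are complex lines for one complex structure. Write $P_3,P_4$ as graphs of maps $T_3,T_4:P_1\to P_2$. Then $T_3^{-1}T_4$ is complex linear on $P_1$. This is impossible, because its eigenvalues are the two cross-ratios, which are real and distinct.

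\medskip

\textbf{(e) Rank six}. For nearly complex planes in $\C^2$, $\xi^+$ is a Lipschitz function of the component $\xi^{2,0}$ of type $(2,0)$. So (\ref{eq:ell}) follows from
\begin{equation}\label{eq:six}
|\xi^{2,0}(x)-\xi^{2,0}(y)|\leq\ep\,|\xi(x)-\xi(y)|+L|x-y|
\end{equation}
with $\ep$ small. In $\C^3$ this condition does not give isolated singularities, however small $\ep>0$ is. The following is a variant of an example of Rosay \cite{R}.

Let $\chi_0$ be a smooth function supported in $\{1<|z|<2\}$ and equal to $1$ near $z_0=3/2$. Put $f=(\chi_0\,(z-z_0),\,1-\chi_0)$ on $\{1\leq|z|\leq2\}$, and extend it to $\C\setminus\{0\}$ by $f(2z)=f(z)$. For $m\geq3$ the map $w=z^mf$ is of class $C^2$, and it is holomorphic near each of its zeros $2^{-j}z_0$. Elsewhere $|\bar\partial w|\leq K|z|^{m-1}$ and $|\partial w|\geq(cm-K)|z|^{m-1}$. Hence $|\bar\partial w|\leq(K/m)|\partial w|$ for $m$ large. Over a small disk, the sum of the graphs of $w$ and of $0$ satisfies (\ref{eq:six}) with $\ep=K/m$, and its singular points accumulate at the origin.

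\end{document}
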